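\documentclass[a4paper]{article}
\usepackage[top=25truemm,bottom=25truemm,left=20truemm,right=20truemm]{geometry}
\usepackage{amsmath,amsthm,amssymb,indentfirst}
\usepackage[shortlabels]{enumitem}
\usepackage{titlesec}
\usepackage{tikz-cd}
\usepackage{hyperref}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ad}{ad}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\Ass}{\mathbf{Ass}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
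\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{deflem}[theorem]{Definition-Lemma}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks
\titleformat{\section}{\large\scshape}{\thesection.}{3pt}{}

\title{\bfseries The Kashiwara--Vergne Associators Coming from\\ Drinfeld Associators in Higher Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Taniguchi attached a solution of the genus $g$ Kashiwara--Vergne equations to each genus $g$ Gonzalez--Drinfeld associator, and asked for the image of this map. For every $g\geq 1$ and every field of characteristic zero, we prove that the map is injective and determine its image. A symplectic expansion comes from a Gonzalez--Drinfeld associator exactly when it carries the logarithms of Dehn twists into the Johnson image of genus $g+1$. The extra handle cannot be dropped for $g=2$. We also show that every Drinfeld associator extends to every genus, with any prescribed framing if $g\geq 2$, and we compute the normaliser of the Johnson image in the stable range.
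\end{abstract}

\noindent\textit{2020 Mathematics Subject Classification: 17B01, 17B40, 18M75, 20F36, 20F40, 57K20.}

\section{Introduction}

Alekseev and Torossian \cite{at} embedded the set of Drinfeld associators \cite{drinfeld} into the set of solutions to the Kashiwara--Vergne (KV) equations; see also \cite{aet}. Both sets have analogues in genus $g$. Gonzalez \cite{gonzalez} defined associators in terms of framed braids on a closed surface. Alekseev--Kawazumi--Kuno--Naef \cite{akkn} defined KV equations for the surface $\Sigma_{g,n+1}$ with $n+1$ boundary components, whose solutions give formality morphisms of the Goldman--Turaev Lie bialgebra. Extending the genus $0$ construction of Massuyeau \cite{mas}, Taniguchi \cite{tan} linked the two theories by a commutative diagram
\[\begin{tikzcd}
	\Ass'_g \arrow[r, "\tilde I_{g,n+1}^f"]\arrow[rd, "I_{g,n+1}^f"'] & \mathrm{SolKV}_{g,n+1}\arrow[d]\\
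	& \mathrm{Form}_{g,n+1}.
\end{tikzcd}\]
Here $\Ass'_g$ is the set of normalised \textit{Gonzalez--Drinfeld associators}, and $f\in\K^n$ prescribes the framing along the boundary. An independent construction by Naef is reported in \cite{tan}. Injectivity is not established there, and the description of the image is posed as Problem 6.10. More recently, Taniguchi \cite{tan2} used the KZB connection to show that $\Ass'_g$ is non-empty over $\mathbb{C}$. Higher genus associators in a different sense had been constructed by Campos--Idrissi--Willwacher \cite{ciw}.\\

In this paper, we solve the problem for all $g\geq 1$. We begin with injectivity and existence.

\begin{theorem*}[Theorem \ref{thm:inj}]
Let $g\geq 1$ and $n\geq 0$. The maps $I^f_{g,n+1}$ and $\tilde I^f_{g,n+1}$ are injective. Every Drinfeld associator over $\K$ with coupling constant $1$ extends to an element of $\Ass'_g$. For $g\geq 2$, the extension and $f$ can be chosen to give any prescribed $\K$-framing on $\Sigma_{g,n+1}$.
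\end{theorem*}

The whole family $\{\tilde I^f_{g,n+1}(\vec Z)\}_{n\geq 0}$ is therefore determined by its member with $n=0$. This member is a \textit{symplectic expansion} $\theta$ of $\pi_1(\Sigma_{g,1})$. Through $\theta$, a Dehn twist $T_\gamma$ acts on the completed free Lie algebra over $H_1(\Sigma_{g,1};\K)$, and its logarithm is a derivation. Let $\fm_g$ be the \textit{Johnson image}, including $\fsp(2g)$ in degree $0$. It is a graded Lie algebra of such derivations, and for $g\geq 3$ it is generated by the symplectic derivations of degrees $0$ and $1$, by a theorem of Hain \cite{hain}. We regard a derivation in genus $g$ as one in genus $g+1$ that vanishes on the new handle.

\begin{maintheorem*}[Theorem \ref{thm:main}]
Let $g\geq 1$. A symplectic expansion $\theta$ lies in the image of $\tilde I_{g,1}$ if and only if
\[
	\log(\theta\, T_\gamma\, \theta^{-1})\in\hat\fm_{g+1}
\]
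for every simple closed curve $\gamma$ on $\Sigma_{g,1}$. It is enough to test a finite set of curves whose twists generate the mapping class group.
\end{maintheorem*}

\noindent The criterion involves neither a Drinfeld associator nor the KV equations. An expansion satisfying it determines the former and solves the latter.

The proof goes through the Lie algebra $\grt'_g$ of the group acting simply transitively on $\Ass'_g$. Let $\grt$ be Drinfeld's Grothendieck--Teichm\"uller Lie algebra. Let $\fr_g=\fsp(2g)\oplus\fr_g^+$ consist of the symplectic derivations that normalise point-pushing (Definition \ref{def:adm}).

\begin{theorem*}[Theorems \ref{thm:grt}, \ref{thm:handle} and \ref{thm:two}]
For $g\geq 1$, there is an exact sequence
\[
	0\to\fr_g^+\to\grt'_g\to\grt\to 0.
\]
We have $\fm_g\subset\fr_g$, and every non-trivial irreducible $\mathrm{Sp}(2g)$-submodule of $\fr_g$ lies in $\fm_{g+1}$. For $g=2$, neither this statement nor the Main Theorem holds with $\fm_g$ in place of $\fm_{g+1}$.
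\end{theorem*}

For elliptic associators, the exact sequence and the extension of Drinfeld associators are due to Enriquez \cite{enriquez}, building on \cite{cee}, and our lift of $\grt$ adapts their formula. Higher genus Lie algebras analogous to $\fr_g$ were introduced by Felder \cite{felder} in terms of graph cohomology. That cohomology agrees with the Johnson image in degree $k$ when $g\geq 3k$, by Felder--Naef--Willwacher \cite{fnw,nw}. The theorem above needs only one extra handle, whatever the degree. Our arguments with derivations of braid Lie algebras are in the tradition of \cite{ntu}.

Combining our results with \cite{fnw,nw}, we obtain two further consequences (Theorem \ref{thm:stable}). The map $\tilde I_{g,1}$ is not surjective for $g\geq 18$. In the stable range, the normaliser of the Johnson image, studied in \cite{mss,hain2}, is an extension of $\grt$ by the Johnson image. We do not decide whether $\fr_g=\fm_g$ in all degrees for $g\neq 2$. For $g=1$, this corresponds to the generation conjecture of \cite{enriquez}.\\

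\noindent\textbf{Organisation of the paper.} Sections \ref{sec:assoc} and \ref{sec:trees} set up associators and Lie algebras of trees. We describe $\grt'_g$ in Section \ref{sec:grt} and deduce injectivity and existence in Section \ref{sec:inj}. Section \ref{sec:johnson} compares $\fr_g$ with the Johnson image. The Main Theorem is proved in Section \ref{sec:image}, and Section \ref{sec:sharp} treats genus $2$ and the stable range. Section \ref{sec:proof} contains the proof of Lemma \ref{lem:rigid}.\\

\noindent\textbf{Conventions.} Throughout, $g\geq 1$ and the ground field $\K$ has characteristic zero. We write $L(\cdot)$ and $T(\cdot)$ for free Lie and free associative algebras. A hat denotes the completion of a graded space.

\section{Gonzalez--Drinfeld Associators and Symplectic Expansions}\label{sec:assoc}

We follow the definitions of \cite{tan}. Let $H=H_g$ be the symplectic vector space with symplectic basis $x^a,y^a$ $(1\leq a\leq g)$, where $(x^a,y^b)=\delta_{ab}$. Put $\omega=\sum_a[x^a,y^a]\in L(H)$.

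For a finite set $I$, the Lie algebra $\ft^f_I$ has generators $t_{ij}=t_{ji}$ $(i,j\in I)$ of weight $2$. Its relations are $[t_{ij},t_{kl}]=0$ and $[t_{ij},t_{ik}+t_{jk}]=0$ for $k,l\notin\{i,j\}$. The Lie algebra $\ft^f_{g,I}$ has further generators $v_i$ of weight $1$, linear in $v\in H$, and the further relations
\begin{gather*}
	[v_i,v'_j]=(v,v')t_{ij}\quad(i\neq j),\qquad [v_k,t_{ij}]=0\quad(k\notin\{i,j\}),\qquad [v_i+v_j,t_{ij}]=0,\\
	\sum_a[x^a_i,y^a_i]+\sum_{j\neq i}t_{ij}=(g-1)t_{ii}.
\end{gather*}
The $t_{ii}$ are central. For $h\in L(H)$, we write $h_i$ for its image under $v\mapsto v_i$. The composition $\circ_k\colon\ft^f_{g,I}\oplus\ft^f_J\to\ft^f_{g,(I\setminus k)\sqcup J}$ replaces each index $k$ by a sum over $J$, and similarly for $\ft^f_I$. The case $J=\varnothing$ is the deletion $\varepsilon^k$.

The operad $\mathbf{PaCD}^f$ and its module $\mathbf{PaCD}^f_g$ have parenthesised permutations as objects. Every hom-set is the completed enveloping algebra of $\ft^f_I$, respectively $\ft^f_{g,I}$. A \textit{Gonzalez--Drinfeld associator} is an object-preserving isomorphism
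\[
	\vec Z\colon(\widehat{\K\mathbf{PaB}}{}^f,\widehat{\K\mathbf{PaB}}{}^f_g)\to(\mathbf{PaCD}^f,\mathbf{PaCD}^f_g).
\]
Its source consists of framed braids in a disk and in the closed surface $\Sigma_g$, with all endpoints in a fixed disk $D\subset\Sigma_g$. The operad part of $\vec Z$ amounts to a Drinfeld associator \cite{barnatan,gonzalez}. The set $\Ass'_g$ consists of those $\vec Z$ with coupling constant $1$ that induce the identity on associated graded spaces.

\begin{theorem}[Taniguchi]\label{thm:tan}
Let $n\geq 0$ and $I=\{1,\dotsc,n,*,0\}$.
\begin{enumerate}[(1)]
	\item \textup{\cite[Section 8]{tan}} The kernel of $\varepsilon^*$ on $\ft^f_{g,I}$ is $L(H_*,t_{1*},\dotsc,t_{n*})\oplus\K t_{**}$.
	\item \textup{\cite[Sections 4--7]{tan}} Let $\vec Z\in\Ass'_g$, and let $p=(\ell_n)(*\,0)$ for a fixed parenthesisation $\ell_n$ of $1\cdots n$. Restricting $\vec Z_p$ to the braids in which only $*$ moves, and setting $t_{**}=0$, gives an expansion $Z_p$ of $\pi_1(\Sigma_{g,n+1})$. The map $I^f_{g,n+1}(\vec Z)=(\mathsf{fr}_{\vec Z,f},Z_p)$ lifts to $\tilde I^f_{g,n+1}$. The framing $\mathsf{fr}_{\vec Z,f}$ equals $f_j-1$ on the $j$-th boundary loop. On a framed $A$- or $B$-loop $\vec\alpha$, it equals $-2$ times the coefficient of $t_{**}$ in $\log\vec Z_{(*0)}(\vec\alpha)$.
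	\item \textup{\cite{tan2}} For $\K=\mathbb{C}$, there is a genus $g$ Gonzalez--Drinfeld associator. After rescaling and applying an element of $\mathrm{Sp}(H)$, it lies in $\Ass'_g$.
\end{enumerate}
\end{theorem}

Put $\pi=\pi_1(\Sigma_{g,1})$. A \textit{symplectic expansion} is a homomorphism $\theta\colon\pi\to\exp\hat L(H)$ that induces the identity on $H$ and sends the boundary loop $\prod_a\alpha_a\beta_a\alpha_a^{-1}\beta_a^{-1}$ to $e^\omega$. Such expansions exist over $\mathbb{Q}$ \cite{mas2}. Any two differ by the exponential of a unique derivation of positive degree that kills $\omega$. For $n=0$, the linear part of the second KV equation determines the framing. So $\mathrm{SolKV}_{g,1}$ is identified with a set of symplectic expansions, and $\tilde I_{g,1}$ becomes
\[
	\vec Z\mapsto\theta_{\vec Z}:=Z_{(*0)}.
\]

\begin{definition}
Let $\grt'_g$ be the graded Lie algebra of derivations of positive degree of the pair $(\mathbf{PaCD}^f,\mathbf{PaCD}^f_g)$. An element $\xi$ consists of derivations $\xi_p$ of $\ft^f_I$ and of $\ft^f_{g,I}$ for each object $p$, together with the values $\sigma_{p,q}\in\ft^f_I$ of $\xi$ on the morphisms $1\colon p\to q$. These data are compatible with relabelling and satisfy
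\begin{equation}\label{eq:der}
\begin{gathered}
	\sigma_{p,q}+\sigma_{q,r}=\sigma_{p,r},\qquad \xi_p-\xi_q=\ad\sigma_{p,q},\\
	\sigma_{p\circ_kp',\,q\circ_kq'}=\sigma_{p,q}\circ_k\sigma_{p',q'},\qquad \xi_{p\circ_kp'}(a\circ_kb)=\xi_p(a)\circ_k\xi_{p'}(b).
\end{gathered}
\end{equation}
\end{definition}

The operad part of $\xi$ vanishes in arities at most $2$. It is determined by $\sigma:=\sigma_{(12)3,1(23)}$, and the values of $\sigma$ on derivations of the operad form $\grt$ \cite{drinfeld,barnatan,gonzalez}. In particular, $\sigma$ is a Lie polynomial without linear term in any two of $t_{12},t_{13},t_{23}$.

At an object of the form $(i\;p')$, the generator $v_i$ comes from arity $2$ by composition. The same holds for $t_{ij}$ at an object containing $(i\,j)$, and arity $1$ is reached by deletion. Hence $\xi$ is determined by $\sigma$ and the elements $\xi_{(*0)}(v_*)$. The same observation shows that $\vec Z'\circ\vec Z^{-1}$ is unipotent for the weight filtration whenever $\vec Z,\vec Z'\in\Ass'_g$. So $\exp\widehat{\grt}{}'_g$ acts freely and transitively on $\Ass'_g$ as soon as this set is non-empty.

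\section{Trees and Point-Pushing}\label{sec:trees}

For a Lie algebra $\mathfrak a$, let $\T(\mathfrak a)$ be the target of its universal invariant symmetric bilinear form $\la\cdot,\cdot\ra$. Inner derivations act on $\T(\mathfrak a)$ by zero. When $\mathfrak a$ is free, we list its generators in place of $\mathfrak a$, call them \textit{letters}, and call the elements of $\T(\mathfrak a)$ \textit{trees}. The \textit{length} of a tree is its number of letters. A tree in a single letter has length $2$.

The partial derivatives $\partial_eX\in\mathfrak a$ of a tree are defined by its first variation $\delta X=\sum_e\la\partial_eX,\delta e\ra$. If $X$ has degree $d$ in the letter $e$, then $\la e,\partial_eX\ra=dX$. We use the standard fact \cite{drinfeld,kontsevich} that
\begin{equation}\label{eq:grad}
	X\mapsto(\partial_eX)_e\ \text{ is a bijection from }\T(\mathfrak a)\text{ onto }\Big\{(a_e)_e:\sum_e[e,a_e]=0\Big\}.
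\end{equation}

Now take as letters the basis of $H$ and some \textit{puncture letters} $z_i$ of weight $2$. The \textit{degree} of a tree is its weight minus $2$. A tree $X$ defines the derivation
\[
	D_X\colon\quad x^a\mapsto-\partial_{y^a}X,\qquad y^a\mapsto\partial_{x^a}X,\qquad z_i\mapsto[z_i,\partial_{z_i}X],
\]
which kills $\omega+\sum_iz_i$. The formula $\{X,Y\}=D_XY$ defines a graded Lie bracket, for which $D$ is a homomorphism \cite{drinfeld,kontsevich,akkn}. By \eqref{eq:grad}, $D$ identifies $\T(H)$ with the derivations of $L(H)$ that kill $\omega$. The part of degree $0$ is $\fsp(H)$. On $\T(H,z)$, the kernel of $D$ is $\K\la z,z\ra$. For $v,v'\in H$ and $S\in\T(\omega,z)$, we have
\begin{equation}\label{eq:examples}
	D_{\la v,z\ra}\colon\ v'\mapsto(v,v')z,\ \ z\mapsto[z,v];\qquad\quad D_S\colon\ v\mapsto[v,\partial_\omega S],\ \ z\mapsto[z,\partial_zS].
\end{equation}

Part (2) of the next lemma expresses the two moment maps of the cotangent bundle of a Lie group in exponential coordinates. These series are familiar from \cite{cee,enriquez}.

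\begin{lemma}\label{lem:subst}
The following substitutions preserve the bracket of trees.
\begin{enumerate}[(1)]
	\item Replacing a puncture letter by a sum $z_1+\dotsb+z_r$ of $r\geq 0$ new puncture letters. The image commutes with $\T(z_1,\dotsc,z_r)$.
	\item Replacing two puncture letters by
	\[
		w=\frac{\sy}{e^{\sy}-1}\,x\quad\text{and}\quad w'=-e^{\sy}w,\qquad \sy=\ad y,
	\]
	where $x,y$ is a new symplectic pair. Here $w+w'=[x,y]$.
\end{enumerate}
\end{lemma}
\noindent Proof. Let $c,c'$ be auxiliary letters that are paired with nothing. A puncture letter satisfies $\{\la c,z\ra,\la c',z\ra\}=\la[c,c'],z\ra$, and two different puncture letters give $0$. By the chain rule, it suffices to check the same identities for the substituted elements. This is clear in (1). The commutation in (1) holds because a tree in $z_1,\dotsc,z_r$ kills their sum and all other letters.

In (2), the tree $\la c,w\ra$ sends $y$ to $\frac{\sy}{1-e^{-\sy}}c$, that is, it sends $e^y$ to $e^yc$. Likewise $\la c,w'\ra$ sends $e^y$ to $-ce^y$. Right and left translations satisfy the required identities. A tree linear in $x$ is determined by its value on $y$, so the trees satisfy them too.\qed\\

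For a finite set $I$, let $\T_I$ be the quotient of $\T(H,z_i\ (i\in I))$ by the trees $\la\omega+\sum_iz_i,\,\cdot\,\ra$, which form a Lie ideal. For any $0\in I$, eliminating $z_0$ identifies $\T_I$ with the Lie algebra $\T(H,z_i\ (i\neq0))$.

\begin{deflem}\label{lem:kappa}
The formulae $\kappa(v_i)=\la v,z_i\ra$ and $\kappa(t_{ij})=\la z_i,z_j\ra$ define Lie algebra maps
\[
	\kappa\colon\ft^f_I\to\T(z_i\ (i\in I))\quad\text{and}\quad\kappa\colon\ft^f_{g,I}\to\T_I.
\]
They turn compositions into the substitutions of Lemma \ref{lem:subst} (1), and they are injective in weights at least $2$.
\end{deflem}
\noindent Proof. The last relation of $\ft^f_{g,I}$ follows from
\begin{equation}\label{eq:two}
	\{\la v,z\ra,\la v',z\ra\}=\la[v,v'],z\ra+(v,v')\la z,z\ra.
\end{equation}
The others follow from \eqref{eq:examples} and Lemma \ref{lem:subst} (1). Compatibility with compositions is clear on generators.

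We prove injectivity for $\ft^f_{g,I}$ by induction on $|I|$. For $I=\{0\}$, we have $\kappa(t_{00})=\la\omega,\omega\ra\neq0$ and $\ft^f_{g,I}/\K t_{00}=L(H)/(\omega)$. This settles $g=1$. For $g\geq2$, the derivation attached to $\kappa(v_0)=-\la v,\omega\ra$ induces $\ad v$ on $L(H)/(\omega)$, whose centre is trivial \cite{ak}.

For the inductive step, it suffices to treat the kernel in Theorem \ref{thm:tan} (1). If $h$ lies in its free summand, induction on the length gives $\kappa(h)=\la h,z_*\ra+O(z_*^2)$, where $t_{j*}$ is read as $z_j$ on the right. Also $\kappa(t_{**})=\la z_*,z_*\ra\neq 0$. So $\kappa$ is injective on the kernel. The same induction applies to $\ft^f_I$.\qed\\

For $I=\{*,0\}$, we write $\T_I=\T(H,z)$ with $z=z_*$ and $z_0=-\omega-z$. The \textit{point-pushing} homomorphism is
\[
	\sP\colon L(H)\to\T(H,z),\qquad \sP(v)=\la v,z\ra,\qquad \sP(h)=\la h,z\ra+O(z^2).
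\]
Put $\fP=\sP(L(H))\oplus\K\la z,z\ra=\kappa(\Ker\varepsilon^*)$. Up to a multiple of $\la z,z\ra$, an element of $\fP$ is determined by its term linear in $z$.

\begin{definition}\label{def:adm}
Put
\[
	\fr_g=\{X\in\T(H):\{X,\fP\}\subset\fP\},
\]
and let $\fr_g^+$ be its part of positive degree. Let $X\in\T(H)$ have positive degree, and let $s\in\T(z_1,z_2)$ have only terms of length at least $3$. The pair $(X,s)$ is \textit{admissible} if $\{X+s(z,z_0),\fP\}\subset\fP$. We denote by $\fn_g$ the space of all $X$ that occur in admissible pairs.
\end{definition}

These conditions are graded, and it suffices to test them on the generators $\sP(v)$. We have
\begin{equation}\label{eq:s}
	\{X,\sP(v)\}=\la D_Xv,z\ra,\qquad \{s(z,z_0),\sP(v)\}=\big\la v,[z,(\partial_{z_1}s)(z,z_0)]\big\ra=O(z^2).
\end{equation}
Hence a homogeneous pair of degree at least $2$ is admissible if and only if
\begin{equation}\label{eq:adm}
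	\{X+s(z,z_0),\sP(h)\}=\sP(D_Xh)\qquad\text{for all }h\in L(H).
\end{equation}
It also follows from \eqref{eq:two} and \eqref{eq:s} that $\fr_g$ contains all trees of degrees $0$ and $1$, and that
\begin{equation}\label{eq:restrict}
	\fr_{g+1}\cap\T(H_g)=\fr_g.
\end{equation}

\begin{lemma}\label{lem:free}
Let $0\neq v\in H$, and let $h\in L(\omega,z_1,\dotsc,z_n)$ have no linear term. If $\la v,h\ra=0$ in $\T(H,z_1,\dotsc,z_n)$, then $h=0$.
\end{lemma}
\noindent Proof. The elements $v,\omega,z_1,\dotsc,z_n$ freely generate a Lie subalgebra. The natural map $\T(v,\omega,z_1,\dotsc,z_n)\to\T(H,z_1,\dotsc,z_n)$ commutes with each $\partial_{z_i}$. It is therefore injective on the span of the trees containing some $z_i$. So $\la v,h\ra$ vanishes already in the source, where we may apply $\partial_v$.\qed

\section{The Genus $g$ Grothendieck--Teichm\"uller Lie Algebra}\label{sec:grt}

Let $\xi\in\grt'_g$. The derivation $\xi_{(*0)}$ preserves $\Ker\varepsilon^*=L(H_*)\oplus\K t_{**}$, and it kills $t_{**}$ and $t_{*0}$, hence also $\omega_*$. So there are unique $X\in\T(H)$ and $\lambda\in H^*$ with
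\begin{equation}\label{eq:X}
	\xi_{(*0)}(v_*)=(D_Xv)_*+\lambda(v)t_{**}.
\end{equation}

\begin{theorem}\label{thm:grt}
The map $\xi\mapsto X$ is an isomorphism of Lie algebras $\grt'_g\cong\fn_g$. The map $\xi\mapsto\sigma$ gives an exact sequence $0\to\fr_g^+\to\grt'_g\to\grt\to0$.
\end{theorem}

The proof consists of four lemmata, in which all elements may be taken homogeneous.

\begin{lemma}\label{lem:topair}
For $\xi\in\grt'_g$, there is an admissible pair $(X,s)$ with $X$ as in \eqref{eq:X}, and $s=0$ if and only if $\sigma=0$. If $X=0$, then $\xi=0$.
\end{lemma}
\noindent Proof. Consider the objects $p=(1\,(*\,0))$, $q=(*\,(1\,0))$ and $r=(0\,(1\,*))$. Identify $\Ker\varepsilon^*/\K t_{**}$ with $L(H,z)$, where $z=t_{1*}$ and $t_{*0}=-\omega-z$. On this Lie algebra, \eqref{eq:der} gives
\[
	\xi_p(\omega+z)=0,\qquad \xi_q(v)=D_Xv,\qquad \xi_r(z)=0.
\]
Up to sign, $\sigma_{p,q}$ and $\sigma_{p,r}$ are relabellings of $\sigma$. So they are Lie polynomials in $\omega$ and $z$ without linear term. We obtain
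\[
	\xi_p(v)=D_Xv+[\sigma_{p,q},v],\qquad \xi_p(z)=[\sigma_{p,r},z],\qquad [\sigma_{p,q},\omega]+[\sigma_{p,r},z]=0.
\]
By \eqref{eq:grad}, there is $S\in\T(\omega,z)$ with $\partial_\omega S=-\sigma_{p,q}$ and $\partial_zS=-\sigma_{p,r}$. It vanishes exactly when $\sigma$ does. By \eqref{eq:examples}, we have $\xi_p=D_{X+S}$ on $L(H,z)$. Define $s$ by $S=s(z,z_0)$.

The element $v_1$ acts on $L(H,z)$ by $D_{\sP(v)}$, and $\xi_p(v_1)=(D_Xv)_1+\lambda(v)t_{11}$. Since $\xi_p$ is a derivation, $[D_{X+S},D_{\sP(v)}]=D_{\sP(D_Xv)}$. As $\Ker D\subset\fP$, the pair $(X,s)$ is admissible.

Suppose that $X=0$ and $s\neq0$. Then \eqref{eq:s}, \eqref{eq:adm} and Lemma \ref{lem:free} give $[z_1,\partial_{z_1}s]=0$. Hence $\partial_{z_1}s=0$ and $s=0$, a contradiction. So $X=0$ implies $\sigma=0$. Now compute $\xi(v_1+v_2)$ in $\ft^f_{g,\{1,2,0\}}$ in two ways, as a sum and by doubling a strand. This gives
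\[
	\lambda(v)(t_{11}+t_{22})=\lambda(v)(t_{11}+2t_{12}+t_{22}).
\]
Thus $\lambda=0$, and so $\xi=0$.\qed\\

We write $s^{12,3}=s(z_1+z_2,z_3)$ and so on, and put $ds=s^{1,2}+s^{12,3}-s^{2,3}-s^{1,23}$. The next lemma explains why the pentagon and hexagon equations need not be imposed.

\begin{lemma}\label{lem:pentagon}
If $(X,s)$ is admissible, then $s^{1,2}=s^{2,1}$ and $ds\in\kappa(\ft^f_{\{1,2,3\}})$.
\end{lemma}
\noindent Proof. We may assume $s\neq0$, so that \eqref{eq:adm} holds. Put $S=s(z,z_0)\in\T(\omega,z)$, $a=\partial_\omega S$ and $b=\partial_zS$. Form $\mathfrak s=L(H,z)\rtimes L(H)$ using the action $D\circ\sP$, and write $h_1$ and $h_2$ for the two copies of $h\in L(H)$. By \eqref{eq:adm}, there is a derivation $\eta$ of $\mathfrak s$ equal to $D_{X+S}$ on the first factor and to $D_X$ on the second.

The derivation $\eta'=\eta+\ad b$ kills $z$, so it preserves the centraliser of $z$. The homomorphism $h\mapsto h_{12}$ defined by $v\mapsto v_1+v_2$ maps $L(H)$ onto a complement of $L(H,z)$ that commutes with $z$. The centraliser of $z$ is therefore $\K z\oplus L(H)_{12}$. For weight reasons, $\eta'(v_1+v_2)$ lies in $L(H)_{12}$. Reduction modulo $L(H,z)$ shows that it equals $(D_Xv)_{12}$. Written out, this is
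\begin{equation}\label{eq:double}
	(D_Xv)_{12}=(D_Xv)_1+(D_Xv)_2+[b-a,v_1]+[b,v_2].
\end{equation}

Map $\mathfrak s$ to $\ft^f_{g,\{1,2,0\}}$ by $z\mapsto t_{12}$. Then $a$ and $b$ become Lie polynomials in $t_{12},t_{10}$ without linear term. Apply $\kappa$ to \eqref{eq:double}, and rewrite the first three terms using \eqref{eq:adm} and Lemma \ref{lem:subst} (1). We get $\{B_1,\la v,z_1\ra\}+\{B_2,\la v,z_2\ra\}=0$, where $B_1,B_2\in\T(z_1,z_2,z_0)$ are
\[
	B_1=s^{1,2}+s^{12,0}-s^{2,0}-s^{1,20}-\kappa(b-a),\qquad B_2=s^{1,2}+s^{12,0}-s^{1,0}-s^{2,10}-\kappa(b).
\]
By Lemma \ref{lem:free}, $[z_1,\partial_{z_1}B_1]+[z_2,\partial_{z_2}B_2]=0$. So by \eqref{eq:grad} there is a tree $C$, not involving $z_0$, with $\partial_{z_i}C=\partial_{z_i}B_i$ for $i=1,2$.

At $z_0=0$, we have $B_1=0$ and $B_2=s^{1,2}-s^{2,1}$. The first equality gives $\partial_{z_1}C=0$, hence $C=0$. The second then gives $s^{1,2}=s^{2,1}$. Finally, $B_1$ does not involve $z_1$ and vanishes at $z_1=0$. So $B_1=0$, which is the claim about $ds$.\qed\\

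Suppose that $s$ is symmetric and $ds\in\kappa(\ft^f_{\{1,2,3\}})$. For an object $p$ on $I$, define $s_p\in\T(z_i\ (i\in I))$ recursively: $s_p=0$ if $|I|\leq1$, and
\[
	s_{(p'p'')}=s_{p'}+s_{p''}+s\Big(\sum_{i\in p'}z_i,\sum_{i\in p''}z_i\Big).
\]
Swapping two blocks leaves $s_p$ unchanged, and moving a parenthesis changes it by a substitution of $\pm ds$. Together with Lemma \ref{lem:subst} (1), this gives
\begin{equation}\label{eq:sp}
	s_p-s_q\in\kappa(\ft^f_I),\qquad \{s_p,\la z_i,z_j\ra\}=0\ \text{ if $p$ contains $(i\,j)$}.
\end{equation}

\begin{lemma}\label{lem:frompair}
For an admissible pair $(X,s)$, there is $\xi\in\grt'_g$ that satisfies \eqref{eq:X} for some $\lambda$ and has $\kappa(\sigma)=ds$.
\end{lemma}
\noindent Proof. By Lemma \ref{lem:pentagon}, \eqref{eq:sp} applies. We claim that $X+s_p$ normalises $\kappa(\ft^f_{g,I})$ in $\T_I$. By \eqref{eq:sp}, we may choose $p$ separately for each generator. For $t_{ij}$ with $i\neq j$, choose $p$ containing $(i\,j)$. For $v_i$, choose $p=(i\;p')$. Then $s_{p'}$ commutes with $\la v,z_i\ra$. The remaining bracket is the image of $\{X+s(z,z_0),\sP(v)\}\in\fP$ under $z\mapsto z_i$ and $z_0\mapsto\sum_{j\neq i}z_j$. This also covers $|I|=1$, and the claim follows. Likewise $s_p$ normalises $\kappa(\ft^f_I)$.

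All these brackets correspond to elements of weight at least $2$. So Definition-Lemma \ref{lem:kappa} allows us to define $\sigma_{p,q}$ and derivations $\xi_p$ by
\[
	\kappa(\sigma_{p,q})=s_p-s_q,\qquad \kappa(\xi_p(a))=\{X+s_p,\kappa(a)\},
\]
with $X$ omitted on the operad. The first line of \eqref{eq:der} is immediate. For the second, note that $s_{p\circ_kp'}$ is the sum of $s_{p'}$ and the substitution of $s_p$, and apply Lemma \ref{lem:subst} (1). Equation \eqref{eq:X} follows from \eqref{eq:s}.\qed

\begin{lemma}\label{lem:lift}
For $\sigma\in\grt$, there is an admissible pair $(X,s)$ with $ds=\kappa(\sigma)$.
\end{lemma}
\noindent Proof. By \cite[Theorem 4.1 and Proposition 4.2]{at}, the pair $\big(\sigma(-z_1-z_2,z_1),\sigma(-z_1-z_2,z_2)\big)$ defines a special derivation whose coboundary is $\sigma(t_{12},t_{23})$. By \eqref{eq:grad}, there is thus a symmetric tree $s$ with $ds=\kappa(\sigma)$. Modulo $z_1+z_2+z_3$, the $\la z_i,z_j\ra$ are central, so $ds$ vanishes. This gives
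\begin{equation}\label{eq:cyclic}
	s(z_1,z_2)=s(z_2,-z_1-z_2).
\end{equation}

Let $w_a,w'_a$ be the series of Lemma \ref{lem:subst} (2) for the pair $x^a,y^a$. The substitution $z_{2a-1}\mapsto w_a$, $z_{2a}\mapsto w'_a$ is a Lie algebra map
\[
	\phi\colon\T(z_1,\dotsc,z_{2g},z)\to\hat\T(H,z).
\]
Fix $a$ and drop it from the notation. Induction with \eqref{eq:examples} gives
\[
	\sP(\sy^nx)=\la\sy^nx,z\ra-\la\sy^{n-1}z,z\ra\qquad(n\geq1).
\]
The last term vanishes for even $n$ and lies in $\fP$ for $n=1$. No other positive powers of $\sy$ occur in $w$ and $w'$. Hence $\phi\la z_j,z\ra\in\hat\fP$ for all $j$.

Fix an object $p$ on $\{1,\dotsc,2g\}$, and let $*$ be the index of $z$. By \eqref{eq:cyclic},
\[
	N:=\phi(s_{(p\,*)})=\phi(s_p)+s(\omega,z)=\phi(s_p)+s(z,z_0).
\]
We show that $N$ normalises $\hat\fP$. Put $N_j=\phi(s_{p\circ_j(j\,*)})$. The difference $s_{p\circ_j(j\,*)}-s_{(p\,*)}$ comes from an element of $\ft^f_{\{1,\dotsc,2g,*\}}$ killed by $\varepsilon^*$. It is therefore a Lie polynomial in the $\la z_i,z\ra$, and $N_j\equiv N$ modulo $\hat\fP$. By \eqref{eq:sp}, it follows that $\{N,\la w,z\ra\}\in\hat\fP$.

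Next, let $\delta=D_{\la y,z\ra}$. It fixes $y$ and the other handles, and $\delta x=-z$, $\delta z=-\sy z$. Hence
\[
	e^\delta z=e^{-\sy}z,\qquad e^\delta(w+z)=w,\qquad e^\delta w'=w'+z.
\]
By invariance under $e^{\sy}$, symmetry and \eqref{eq:cyclic},
\[
	e^\delta s(w,z)=s(w-e^{-\sy}z,e^{-\sy}z)=s(-w'-z,z)=s(w',z).
\]
These formulae show $e^\delta N_{2a-1}=N_{2a}$, so $(e^\delta-1)N\in\hat\fP$. The operator $\delta/(e^\delta-1)$ preserves $\hat\fP$, so $\{\la y,z\ra,N\}=\delta N\in\hat\fP$.

The elements $\la w_a,z\ra$, $\la y^a,z\ra$ and $\la z,z\ra$ topologically generate $\hat\fP$. So $N$ normalises $\hat\fP$, and we take for $X$ the component of $\phi(s_p)$ of the same degree as $s$.\qed\\

\noindent\textbf{Proof of Theorem \ref{thm:grt}.} The map $\xi\mapsto X$ is a Lie algebra map by construction. It is injective with values in $\fn_g$ by Lemma \ref{lem:topair}, and onto $\fn_g$ by Lemma \ref{lem:frompair}. The same two lemmata show that $\sigma=0$ exactly when $X\in\fr_g^+$. Surjectivity onto $\grt$ follows from Lemmata \ref{lem:frompair} and \ref{lem:lift}.\qed

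\section{Injectivity and Existence}\label{sec:inj}

\begin{theorem}\label{thm:inj}
Let $g\geq1$ and $n\geq0$.
\begin{enumerate}[(1)]
	\item For every $f\in\K^n$, the maps $I^f_{g,n+1}$ and $\tilde I^f_{g,n+1}$ are injective.
	\item The image of $\tilde I_{g,1}$ is a single orbit of $\exp\hat\fn_g$. Every Drinfeld associator over $\K$ with coupling constant $1$ is the operad part of some $\vec Z\in\Ass'_g$.
	\item If $g\geq2$, this $\vec Z$ and $f$ can be chosen so that $\mathsf{fr}_{\vec Z,f}$ is any given $\K$-framing on $\Sigma_{g,n+1}$.
\end{enumerate}
\end{theorem}
\noindent Proof. (1) Deleting the strands $1,\dotsc,n$ recovers $\theta_{\vec Z}$ from $Z_p$. By \eqref{eq:X}, replacing $\vec Z$ by $e^\xi\vec Z$ replaces $\theta_{\vec Z}$ by $e^{D_X}\theta_{\vec Z}$. So the claim follows from Theorem \ref{thm:grt}.

(2) We first descend from $\mathbb{C}$ to $\mathbb{Q}$. Take $\vec Z$ over $\mathbb{C}$ by Theorem \ref{thm:tan} (3), and a rational symplectic expansion $\theta_0$. Write $\theta_{\vec Z}=e^{D_X}\theta_0$, and let $X_k$ be the lowest term of $X$, of degree $k$. A field automorphism $\alpha$ of $\mathbb{C}$ acts on $\Ass'_g$ through the coefficients. Comparing $\alpha\vec Z$ with $\vec Z$ gives $\alpha X_k-X_k\in\fn_g$. The space $\fn_g$ is defined over $\mathbb{Q}$, so $X_k$ is the sum of an element of $\fn_g$ and a rational tree. Modifying $\vec Z$ by the former and $\theta_0$ by the latter increases $k$. In the limit, $\theta_{\vec Z}$ is rational. By (1), $\vec Z$ is then fixed by every $\alpha$, so it is rational.

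Thus $\Ass'_g$ is non-empty over every $\K$. Both claims now follow from Theorem \ref{thm:grt}, since $\exp\widehat\grt$ acts transitively on Drinfeld associators with coupling constant $1$ \cite{drinfeld}.

(3) We use Theorem \ref{thm:tan} (2). The values on boundary loops are set by $f$. Any $X$ of degree $1$ lies in $\fr_g$, so the corresponding $e^\xi$ preserves the operad part. It changes the framing on the $A$- and $B$-loops by $-2\lambda$, where
\[
	\la D_Xv,z\ra=\sP(D_Xv)+\lambda(v)\la z,z\ra.
\]
For $X=\la x^2,[x^1,y^1]\ra$, equation \eqref{eq:two} gives $\lambda(y^2)=-1$. The $\mathrm{Sp}(H)$-equivariant map $X\mapsto\lambda\in H^*$ is therefore non-zero, hence surjective.\qed

\section{The Johnson Image and One Extra Handle}\label{sec:johnson}

Let $\Gamma$ be the mapping class group of $\Sigma_{g,1}$, and let $\theta$ be a symplectic expansion. For a simple closed curve $\gamma$, put
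\[
	\tau_\theta(\gamma)=\tfrac12\la\log\theta(\gamma),\log\theta(\gamma)\ra\in\hat\T(H).
\]
Kawazumi and Kuno \cite{kk} proved that $\log(\theta T_\gamma\theta^{-1})=\pm D_{\tau_\theta(\gamma)}$, with a sign depending only on conventions.

\begin{definition}
Let $\fl_\theta\subset\hat\T(H)$ be the closed Lie subalgebra generated by all $\tau_\theta(\gamma)$. The \textit{Johnson image} $\fm_g\subset\T(H)$ is the span of the lowest-degree terms of the elements of $\fl_\theta$.
\end{definition}

Dehn twists generate $\Gamma$ and act unipotently, so $\fl_\theta$ is the Lie algebra of the Zariski closure of $\theta\Gamma\theta^{-1}$. In particular, any set of curves whose twists generate $\Gamma$ suffices to generate $\fl_\theta$. The lowest term of a derivation of the Malcev Lie algebra of $\pi$ does not depend on an expansion. Hence $\fm_g$ is independent of $\theta$, and $\fm_g\subset\fm_{g+1}$. The Lie algebra $\fm_g$ contains $\fsp(H)$, and it contains all trees of degree $1$ by Johnson \cite{johnson}. For $g\geq3$, these generate $\fm_g$, and its positive part is spanned by the images of the Johnson homomorphisms \cite{hain,hain2}.

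The next fact is known from the study of elliptic monodromy \cite{cee,enriquez}. We include a short proof.

\begin{lemma}\label{lem:eps}
If $x,y\in H$ satisfy $(x,y)=\pm1$ and $n$ is even, then $\la x,(\ad y)^nx\ra\in\fm_g$.
\end{lemma}
\noindent Proof. We may assume $g=1$, $x=x^1$ and $y=y^1$. By the Levi--Malcev theorem, we may choose $\theta$ with $\fsp(H)\subset\fl_\theta$. Put $A=\log\theta(\alpha_1)$. Modulo terms containing $x$ at least twice, the boundary condition reads $(1-e^{\sy})A=[x,y]$. So $A=w+O(x^2)$, and
\[
	2\tau_\theta(\alpha_1)=\la w,w\ra+O(x^3)=\sum_{n\text{ even}}(1-n)\frac{B_n}{n!}\la x,\sy^nx\ra+O(x^3),
\]
where the $B_n$ are the Bernoulli numbers. None of these coefficients vanishes. Since $\fl_\theta$ is closed and stable under $\la x,y\ra$, it contains the part of $\tau_\theta(\alpha_1)$ with $\deg_x-\deg_y=2-n$. The lowest term of this part is a non-zero multiple of $\la x,\sy^nx\ra$.\qed\\

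Let $R_g=\mathrm{Sp}(H)\ltimes\exp\hat\fr_g^+$. It is a pro-algebraic group with Lie algebra $\hat\fr_g$.

\begin{lemma}\label{lem:mcg}
For $\vec Z\in\Ass'_g$ and $\theta=\theta_{\vec Z}$, we have $\fl_\theta\subset\hat\fr_g$.
\end{lemma}
\noindent Proof. Represent $T_\gamma$ by a diffeomorphism of $\Sigma_g$ supported outside $D$. It acts on the module $\mathbf{PaB}^f_g$, fixing the objects and commuting with the action of the operad. Hence $\vec ZT_\gamma\vec Z^{-1}$ is the product of an element of $\mathrm{Sp}(H)$ and some $e^\xi$ with $\sigma=0$. By Theorem \ref{thm:grt}, $\theta T_\gamma\theta^{-1}$ lies in $R_g$. It is unipotent, so its logarithm lies in $\hat\fr_g$.\qed\\

For a converse, we regard the pushed puncture as a foot of a new handle.

\begin{theorem}\label{thm:handle}
For $g\geq1$, we have $\fm_g\subset\fr_g$ and $\{\fsp(H_{g+1}),\fr_g\}\subset\fm_{g+1}$. In particular, every non-trivial irreducible $\mathrm{Sp}(H_g)$-submodule of $\fr_g$ lies in $\fm_{g+1}$.
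\end{theorem}
\noindent Proof. The first inclusion follows from Theorem \ref{thm:inj} and Lemma \ref{lem:mcg}.

Let $x,y$ be the new symplectic pair. By Lemma \ref{lem:subst} (2), $z\mapsto w$ defines a Lie algebra map $\phi\colon\T(H_g,z)\to\hat\T(H_{g+1})$. For $v\in H_g$, we have
\[
	\phi\sP(v)=\sum_{n\geq0}\frac{B_n}{n!}\la v,\sy^nx\ra.
\]
The terms with $n\leq1$ lie in $\fm_{g+1}$. For even $n$, Lemma \ref{lem:eps} gives
\[
	-2\la v,\sy^nx\ra=\{\la v,y\ra,\la x,\sy^nx\ra\}\in\fm_{g+1}.
\]
The remaining Bernoulli numbers vanish. Therefore $\phi\sP(L(H_g))\subset\hat\fm_{g+1}$.

Let $X\in\fr_g$ be homogeneous. If its degree is at most $1$, then $X\in\fm_{g+1}$. Otherwise $\la D_Xv,z\ra=\sP(D_Xv)$ by \eqref{eq:adm}, so $\la D_Xv,w\ra\in\hat\fm_{g+1}$. Its lowest term is
\[
	\la D_Xv,x\ra=\{X,\la v,x\ra\}\in\fm_{g+1}.
\]
The elements $Y\in\fsp(H_{g+1})$ with $\{X,Y\}\in\fm_{g+1}$ form a Lie subalgebra. It contains all $\la v,x\ra$ and the copy of $\mathfrak{sl}_2$ of the new handle. These generate $\fsp(H_{g+1})$.\qed

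\section{The Image}\label{sec:image}

The remaining ingredient is the following rigidity statement, which we prove in Section \ref{sec:proof}.

\begin{lemma}\label{lem:rigid}
Let $X\in\T(H)$ be homogeneous of positive degree. If $\{X,\fm_g\}\subset\fr_g$, then $X\in\fn_g$.
\end{lemma}

\begin{theorem}\label{thm:main}
Let $g\geq1$. For a symplectic expansion $\theta$, the following are equivalent:
\begin{enumerate}[(1)]
	\item $\theta=\theta_{\vec Z}$ for some $\vec Z\in\Ass'_g$, which is then unique;
	\item $\tau_\theta(\gamma)\in\hat\fr_g$ for every simple closed curve $\gamma$;
	\item $\tau_\theta(\gamma)\in\hat\fm_{g+1}$ for every simple closed curve $\gamma$.
\end{enumerate}
In (2) and (3), it suffices to take a set of curves whose twists generate $\Gamma$.
\end{theorem}
\noindent Proof. Uniqueness is Theorem \ref{thm:inj} (1). The last claim holds because such curves generate $\fl_\theta$. The implication (1)$\Rightarrow$(2) is Lemma \ref{lem:mcg}. The implication (3)$\Rightarrow$(2) follows from $\fm_{g+1}\subset\fr_{g+1}$ and \eqref{eq:restrict}.

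(2)$\Rightarrow$(3): Let $\mathfrak q\subset\fr_g$ be the subalgebra generated by $\{\fsp(H),\fr_g\}$ and the central element $\la\omega,\omega\ra$. The latter is $2\tau_\theta$ of the boundary curve, so it lies in $\fm_g$. By Theorem \ref{thm:handle}, $\mathfrak q\subset\fm_{g+1}$. We have $\fr_g=\fr_g^{\mathrm{Sp}}\oplus\{\fsp(H),\fr_g\}$, and the first summand normalises the second. So $\mathfrak q$ is an ideal containing $\fsp(H)$, and we obtain a homomorphism
\[
	\Gamma\to R_g\to\exp(\hat\fr_g/\hat{\mathfrak q})
\]
to a pro-unipotent group. It kills the boundary twist. The quotient of $\Gamma$ by this twist has finite abelianisation \cite{fm}, so the homomorphism is trivial. Hence every $\tau_\theta(\gamma)$ lies in $\hat{\mathfrak q}$.

(2)$\Rightarrow$(1): Choose $\vec Z\in\Ass'_g$ and write $\theta=e^{D_X}\theta_{\vec Z}$. Let $X_k$ be the lowest term of $X$, of degree $k$. Take $Y\in\fl_{\theta_{\vec Z}}$ with lowest term $Y_j$, of degree $j$. Both $Y$ and $e^{\ad X}Y\in\fl_\theta$ lie in $\hat\fr_g$. The term of degree $j+k$ of their difference is $\{X_k,Y_j\}$. Thus $\{X_k,\fm_g\}\subset\fr_g$, and $X_k\in\fn_g$ by Lemma \ref{lem:rigid}. By Theorem \ref{thm:grt}, $X_k$ comes from some $\xi\in\grt'_g$ of degree $k$. Replacing $\vec Z$ by $e^\xi\vec Z$ increases $k$. The resulting sequence converges to an associator with $\theta_{\vec Z}=\theta$.\qed

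\begin{remark}
The theorem also describes the image of $\Ass'_g$ in $\prod_{n\geq0}\mathrm{SolKV}_{g,n+1}$. By Theorem \ref{thm:inj} (1), this image projects bijectively onto the set of expansions $\theta$ satisfying (3). Such a $\theta$ determines a Drinfeld associator. The other components are obtained by applying this associator to braids inside $D$, and $\theta$ to the $A$- and $B$-loops.
\end{remark}

\section{Genus $2$ and the Stable Range}\label{sec:sharp}

One might expect that $\fr_g=\fm_g$. This would say that two Gonzalez--Drinfeld associators over the same Drinfeld associator differ by an element of the Zariski closure of the mapping class group. It fails in genus $2$.

\begin{theorem}\label{thm:two}
The tree $X=\big\la x^1,[(\ad x^2)x^1,(\ad x^2)^5x^1]\big\ra$ of degree $7$ lies in $\fr_2$ but not in $\fm_2$. Moreover, there is $\vec Z\in\Ass'_2$ with $\fl_{\theta_{\vec Z}}\not\subset\hat\fm_2$.
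\end{theorem}
\noindent Proof. Evaluate $X$ in $\mathfrak{gl}_3$ with the trace form, at $x^1=E_{12}+E_{23}+E_{31}$ and $x^2=\mathrm{diag}(3,2,0)$. The value is the determinant with rows $(1,c,c^5)$ for $c=1,2,-3$, which is $-120$. So $X\neq0$. For $h\in L(x^1,x^2)$, we have $\sP(h)=\la h,z\ra$, since no two letters of $h$ pair non-trivially. As $D_X(H)\subset L(x^1,x^2)$, this gives $X\in\fr_2$.

The hyperelliptic involution preserves the isotopy class of every unoriented simple closed curve on the closed surface of genus $2$ \cite{fm}. Let $\iota\in\Gamma$ be a lift of it. Then $\tau_\theta(\iota\gamma)$ and $\tau_\theta(\gamma)$ have the same image in the Lie algebra $\hat\T_\varnothing=\hat\T(L(H)/(\omega))$. So $\iota$ fixes the image of $\fl_\theta$ pointwise. It acts on $H$ by $-1$, hence on lowest terms of degree $k$ by $(-1)^k$. Therefore the elements of $\fm_2$ of odd degree vanish in $\T_\varnothing$. On the other hand, $y^a\mapsto0$ defines a map $\T_\varnothing\to\T(x^1,x^2)$ that fixes $X$. Thus $X\notin\fm_2$.

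Finally, both $\theta=\theta_{\vec Z}$ and $e^{D_X}\theta$ come from $\Ass'_2$. If both of their Lie algebras lay in $\hat\fm_2$, the argument for (2)$\Rightarrow$(1) above would give $\{X,\fm_2\}\subset\fm_2$. This is impossible, as $\{X,\la x^1,y^1\ra\}$ is a non-zero multiple of $X$.\qed\\

For large genus, we use the following results of \cite{fnw}, in the form given in \cite[Section 3]{nw}. Fix a degree $k\geq2$. Let $\mathsf{GC}^\ell(H)$ be the complex of $\ell$-loop graphs with $k+2-2\ell$ decorations in $H$, with the vertex-splitting differential. It is a homogeneous polynomial functor of $H$. For $\ell\geq1$, there is a \textit{higher Enomoto--Satoh trace} with values in $H^1(\mathsf{GC}^\ell(H))$, defined on the trees of degree $k$ killed by all earlier traces. The traces are $\mathrm{Sp}(H)$-equivariant and compatible with $H_g\subset H_{g+1}$. For $g\geq3k$, their joint kernel is the degree $k$ part of $\fm_g$. The first trace is the classical Enomoto--Satoh trace, that is, the divergence of \cite{akkn}. For $k=6$ and $g\geq 18$, its kernel modulo $\fm_g$ contains the non-trivial representation $[1^4]$; see also \cite{mss,ks}.

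\begin{theorem}\label{thm:stable}
Let $k\geq2$.
\begin{enumerate}[(1)]
	\item For $g\geq3k$, the Lie algebras $\fr_g$ and $\fm_g$ agree in degree $k$.
	\item For $g\geq3k+3$, the normaliser of $\fm_g$ in $\T(H)$ agrees with $\fn_g$ in degree $k$. Its quotient by $\fm_g$ in this degree is isomorphic to the part of $\grt$ of length $k/2$, which is zero for odd $k$.
	\item For $g\geq18$, the map $\tilde I_{g,1}$ is not surjective.
\end{enumerate}
\end{theorem}
\noindent Proof. (1) Let $X\in\fr_g$ have degree $k$, and suppose that it has a first non-zero trace $c\in H^1(\mathsf{GC}^\ell(H_g))$. By Theorem \ref{thm:handle}, the image of $c$ in genus $g+1$ is killed by all $\la v,x\ra$, with $v\in H_g$ and $x$ in the new handle. These operators act on $c$ as the polarisations from $H_g$ to the new letter $x$. So $c$ has no decorations. The undecorated graphs form Kontsevich's complex $\mathsf{GC}_2$, shifted so that the tetrahedron has degree $3$ \cite{fnw,nw}. Thus $c\in H^{-2}(\mathsf{GC}_2)$. This group vanishes by Willwacher's theorem $H^{<0}(\mathsf{GC}_2)=0$ \cite{willwacher}. So all traces of $X$ vanish, and $X\in\fm_g$.

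(2) One inclusion is Lemma \ref{lem:rigid}. Conversely, $\fn_g$ normalises $\fr_g$ by Theorem \ref{thm:grt} and the $\mathrm{Sp}(H)$-invariance of $\xi\mapsto\sigma$. So by (1), an element of $\fn_g$ of degree $k$ sends the parts of $\fm_g$ of degrees $0$ and $1$ into $\fm_g$. These parts generate $\fm_g$. The quotient is then given by (1) and Theorem \ref{thm:grt}.

(3) By (1), $\fn_g/\fm_g$ is a trivial representation in degree $6$. So there is a tree $X\notin\fn_g$ of degree $6$ with zero divergence. Then $e^{D_X}$ lies in the graded KV group of \cite{akkn}, and $e^{D_X}\theta_{\vec Z}$ is a KV associator. It is not in the image, by Theorem \ref{thm:inj} (2).\qed

\begin{remark}
The first Galois obstruction in the normaliser is described explicitly in \cite{mss2}. A recent preprint \cite{openai} proves that $\grt$ is free with one generator in each odd length at least $3$. This makes the dimensions in (2) explicit, but we have not used it.
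\end{remark}

\section{Proof of Lemma \ref{lem:rigid}}\label{sec:proof}

Fix $m\geq1$ and put $M=T(H)^{\otimes m}$. The Lie algebra $L(H)$ acts on $M$ by the diagonal adjoint action, which we write as $h\cdot f$. The derivations $D_Y$ with $Y\in\T(H)$ also act diagonally.

\begin{lemma}\label{lem:omega}
If $f\in M$ satisfies $\omega\cdot f=0$, then $f\in\K[\omega]^{\otimes m}$.
\end{lemma}
\noindent Proof. Let $C$ be a graded complement of $\K\omega$ in $L(H)$. The operator $\ad\omega$ preserves $C$, and it is injective there because $L(H)$ is free. It is then injective on $C^{\otimes j}$ for $j\geq1$, as one sees from the component of highest weight in the first factor. The Poincar\'e--Birkhoff--Witt isomorphism identifies $M$ equivariantly with $\K[\omega]^{\otimes m}\otimes S(C)^{\otimes m}$. The summands other than $\K[\omega]^{\otimes m}$ embed into sums of such $C^{\otimes j}$.\qed\\

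In the next proof, we encode powers of one letter by commuting variables, as in \'Ecalle's mould calculus.

\begin{lemma}\label{lem:cocycle}
Let $F\colon L(H)\to M$ be a $1$-cocycle that commutes with $D_Y$ for all $Y\in\fm_g$ of even degree. Suppose that $F(v)$ has no component of weight $1$ for any $v\in H$. Then there is $f\in M$ with $F(h)=h\cdot f$ for all $h$.
\end{lemma}
\noindent Proof. Put $x=x^1$ and $y=y^1$. The \textit{pattern} of a monomial of $M$ is the $m$-tuple of words obtained by erasing all letters $x$. Fix a pattern $W$ with $r$ letters. The monomials of pattern $W$ span a polynomial ring in $r+m$ variables, one for each gap, where an exponent counts the letters $x$ in that gap. We write $f_W$ for the component of $f\in M$ in this ring.

Let $u_j$ be the variable to the left of the $j$-th letter of $W$ minus the variable to its right. The linear forms $u_1,\dotsc,u_r$ are independent. Applying $\ad x$ to the $j$-th letter is multiplication by $u_j$. The action of $x$ is multiplication by $u_W:=u_1+\dotsb+u_r$.

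For even $n\geq2$, let $\delta_n$ be the derivation attached to $-\frac12\la y,(\ad x)^ny\ra$. This tree lies in $\fm_g$ by Lemma \ref{lem:eps}. We have $\delta_nx=(\ad x)^ny$, and $\delta_n$ kills the other handles. Since $\delta_n[x,y]=0$, the element $\delta_ny$ has pattern $yy$ and polynomial $(u_2^n-u_1^n)/(u_1+u_2)$. It follows that
\begin{equation}\label{eq:lhs}
	\big(\delta_nF(x)\big)_W=\sum_{j=1}^ru_j^nR_j
\end{equation}
with rational functions $R_j$ that do not depend on $n$.

On the other hand, the cocycle identity gives
\[
	F\big((\ad x)^ny\big)=x^n\cdot F(y)-\sum_{i=0}^{n-1}x^{n-1-i}\cdot\big((\ad x)^iy\big)\cdot F(x).
\]
The action of $y$ inserts a new letter at the beginning or the end of a tensor factor. Write $(y\cdot F(x))_W=\sum_jA_j$, where $A_j$ collects the terms in which the new letter is the $j$-th letter of $W$. Then
\begin{equation}\label{eq:rhs}
	F(\delta_nx)_W=u_W^n\,F(y)_W-\sum_{j=1}^r\frac{u_W^n-u_j^n}{u_W-u_j}A_j\qquad(r\geq2).
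\end{equation}

By assumption, \eqref{eq:lhs} and \eqref{eq:rhs} agree for all even $n\geq2$. For $r\geq2$, the rational functions $u_W^2,u_1^2,\dotsc,u_r^2$ are distinct and non-zero. By Vandermonde's determinant, the coefficient of $u_W^n$ must vanish:
\begin{equation}\label{eq:poles}
	F(y)_W=\sum_{j=1}^r\frac{A_j}{u_W-u_j}\qquad(r\geq2).
\end{equation}
The left-hand side is a polynomial, and the denominators are pairwise non-proportional linear forms. So $u_W-u_j$ divides $A_j$ for each $j$.

Let $W'$ be a pattern with at least one letter. Form $W$ by putting $y$ in front of a non-empty word of $W'$, and let $j$ be the position of this $y$. Then $A_j=F(x)_{W'}$ and $u_W-u_j=u_{W'}$. Hence we may define $f\in M$ by
\[
	f_{W'}=F(x)_{W'}/u_{W'}
\]
for all such $W'$, with no component of the empty pattern.

Now $F(x)-x\cdot f$ is the part of $F(x)$ of the empty pattern. By \eqref{eq:poles}, $F(y)-y\cdot f$ is the part of $F(y)$ whose pattern has at most one letter. Since $F$ commutes with $D_{\la x,y\ra}$, the number $\deg_x-\deg_y$ equals $1$ on $F(x)$ and $-1$ on $F(y)$. Both parts therefore have weight $1$, and they vanish by assumption. So $F(x)=x\cdot f$ and $F(y)=y\cdot f$. This completes the case $g=1$.

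For $g\geq2$, let $\mathfrak a\subset\fsp(H)$ be the annihilator of $x$. For $Y\in\mathfrak a$, we have $x\cdot D_Yf=D_YF(x)=0$. So $D_Yf$ lies in $\K[x]^{\otimes m}$, on which $\mathfrak a$ acts by zero. Hence $\{\mathfrak a,\mathfrak a\}$ kills $f$. This subalgebra contains $\la v,x\ra$ for every $v$ orthogonal to $x$ and $y$. Applying $D_{\la v,x\ra}$ to $F(y)=y\cdot f$ gives $F(v)=v\cdot f$. So the two cocycles agree on $H$, and therefore everywhere.\qed\\

\noindent\textbf{Proof of Lemma \ref{lem:rigid}.} Trees of degree $1$ lie in $\fr_g$, so we assume that $X$ has degree $k\geq2$. Let $\T(H)$ act on linear maps $E\colon L(H)\to\T(H,z)$ by
\[
	(Y\star E)(h)=\{Y,E(h)\}-E(D_Yh).
\]
By \eqref{eq:adm}, $Y\star\sP=0$ for homogeneous $Y\in\fr_g$ of degree at least $2$, and clearly also in degree $0$. Let $\mathcal C$ be the space of maps $E$ of degree $k$ such that
\begin{itemize}
	\item $E$ is a $1$-cocycle for the action of $L(H)$ through $\sP$;
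	\item $Y\star E=0$ for all $Y\in\fm_g$ of even degree;
	\item $E(\omega)=0$, and all values of $E$ are $O(z^2)$.
\end{itemize}

The map $X\star\sP$ lies in $\mathcal C$. It is a cocycle because $\sP$ is a homomorphism. For $Y\in\fm_g$ of even degree, the hypothesis and $\fm_g\subset\fr_g$ give
\[
	Y\star(X\star\sP)=\{Y,X\}\star\sP+X\star(Y\star\sP)=0.
\]
The last condition holds because $\sP(h)=\la h,z\ra+O(z^2)$ and $\sP(\omega)=\la\omega,z\ra+g\la z,z\ra$.

Let $S\in\T(\omega,z)$ have degree $k$ and be $O(z^2)$. Then the coboundary $h\mapsto\{\sP(h),S\}$ also lies in $\mathcal C$. Indeed, $S$ commutes with $\T(H)$. Moreover, $D_S$ kills $\omega+z$, $\la\omega,\omega\ra$ and $\la z,z\ra$, hence also $\sP(\omega)$. We show that every $E\in\mathcal C$ is such a coboundary.

Suppose that $E\neq0$. Let $m\geq2$ be the lowest degree in $z$ occurring in its values, and let $E_m$ be the corresponding component. Modulo terms of higher degree in $z$, the tree $\sP(h)$ acts by $z\mapsto[z,h]$ and $v\mapsto0$. Inner derivations kill trees, so this is the same as the action $z\mapsto0$, $v\mapsto[h,v]$. The latter commutes with $\partial_z$, and so does $D_Y$ for $Y\in\T(H)$.

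Identify the part of $T(H,z)$ of degree $m-1$ in $z$ with $M$. Then $F=\partial_z\circ E_m$ is a $1$-cocycle with values in $M$, commuting with $D_Y$ for $Y\in\fm_g$ of even degree. Its values have no component of weight $1$, since a tree with one letter from $H$ and $m\geq2$ letters $z$ is zero. By Lemma \ref{lem:cocycle}, $F(h)=h\cdot f$ for some $f\in M$, which we may take homogeneous. Since $F(\omega)=0$, Lemma \ref{lem:omega} gives $f\in T(\omega,z)$.

Let $\mathrm{pr}\colon T(H,z)\to L(H,z)$ be the Poincar\'e--Birkhoff--Witt projection. It commutes with the derivations of $L(H,z)$ and maps $T(\omega,z)$ to $L(\omega,z)$. Put
\[
	S_m=\frac1m\la z,\mathrm{pr}(f)\ra\in\T(\omega,z).
\]
Then $E_m(h)=\frac1m\la z,F(h)\ra=h\cdot S_m$. Subtracting the coboundary of $S_m$ from $E$ therefore increases $m$. The degree $k$ bounds $m$, so the process terminates.

Applying this to $X\star\sP$, we find $S\in\T(\omega,z)$ with
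\[
	\{X+S,\sP(h)\}=\sP(D_Xh)\qquad\text{for all }h\in L(H).
\]
The only possible term of $S$ of length $2$ is a multiple of the central element $\la z,z\ra$, which we discard. Writing $S=s(z,z_0)$, we obtain an admissible pair $(X,s)$. Hence $X\in\fn_g$.\qed

\small
\begin{thebibliography}{AKKN18}
\bibitem[AET10]{aet} A.~Alekseev, B.~Enriquez and C.~Torossian. Drinfeld associators, braid groups and explicit solutions of the Kashiwara--Vergne equations. \textit{Publ. Math. IH\'ES} 112 (2010), 143--189.
\bibitem[AKKN18]{akkn} A.~Alekseev, N.~Kawazumi, Y.~Kuno and F.~Naef. The Goldman--Turaev Lie bialgebra and the Kashiwara--Vergne problem in higher genera. arXiv:1804.09566.
\bibitem[AT12]{at} A.~Alekseev and C.~Torossian. The Kashiwara--Vergne conjecture and Drinfeld's associators. \textit{Ann. of Math.} 175 (2012), 415--463.
\bibitem[AK87]{ak} M.~Asada and M.~Kaneko. On the automorphism group of some pro-$l$ fundamental groups. \textit{Adv. Stud. Pure Math.} 12 (1987), 137--159.
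\bibitem[BN98]{barnatan} D.~Bar-Natan. On associators and the Grothendieck--Teichm\"uller group I. \textit{Selecta Math.} 4 (1998), 183--212.
\bibitem[CEE09]{cee} D.~Calaque, B.~Enriquez and P.~Etingof. Universal KZB equations: the elliptic case. \textit{Progr. Math.} 269 (2009), 165--266.
\bibitem[CIW19]{ciw} R.~Campos, N.~Idrissi and T.~Willwacher. Configuration spaces of surfaces. arXiv:1911.12281.
\bibitem[Dri91]{drinfeld} V.~Drinfeld. On quasitriangular quasi-Hopf algebras and on a group that is closely connected with $\mathrm{Gal}(\overline{\mathbb{Q}}/\mathbb{Q})$. \textit{Leningrad Math. J.} 2 (1991), 829--860.
\bibitem[Enr14]{enriquez} B.~Enriquez. Elliptic associators. \textit{Selecta Math.} 20 (2014), 491--584.
\bibitem[FM12]{fm} B.~Farb and D.~Margalit. \textit{A Primer on Mapping Class Groups}. Princeton University Press, 2012.
\bibitem[Fel21]{felder} M.~Felder. Graph complexes and higher genus Grothendieck--Teichm\"uller Lie algebras. arXiv:2105.02056.
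\bibitem[FNW23]{fnw} M.~Felder, F.~Naef and T.~Willwacher. Stable cohomology of graph complexes. \textit{Selecta Math.} 29 (2023).
\bibitem[Gon20]{gonzalez} M.~Gonzalez. Surface Drinfeld torsors I: higher genus associators. arXiv:2004.07303.
\bibitem[Hai97]{hain} R.~Hain. Infinitesimal presentations of the Torelli groups. \textit{J. Amer. Math. Soc.} 10 (1997), 597--651.
\bibitem[Hai20]{hain2} R.~Hain. Johnson homomorphisms. \textit{EMS Surv. Math. Sci.} 7 (2020), 33--116.
\bibitem[Joh80]{johnson} D.~Johnson. An abelian quotient of the mapping class group $\mathcal{I}_g$. \textit{Math. Ann.} 249 (1980), 225--242.
\bibitem[KK14]{kk} N.~Kawazumi and Y.~Kuno. The logarithms of Dehn twists. \textit{Quantum Topol.} 5 (2014), 347--423.
\bibitem[Kon93]{kontsevich} M.~Kontsevich. Formal (non)commutative symplectic geometry. In \textit{The Gelfand Mathematical Seminars, 1990--1992}, Birkh\"auser, 1993, 173--187.
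\bibitem[KS25]{ks} Y.~Kuno and M.~Sato. On the 2-loop part of the Johnson cokernel. arXiv:2508.19041.
\bibitem[Mas12]{mas2} G.~Massuyeau. Infinitesimal Morita homomorphisms and the tree-level of the LMO invariant. \textit{Bull. Soc. Math. France} 140 (2012), 101--161.
\bibitem[Mas18]{mas} G.~Massuyeau. Formal descriptions of Turaev's loop operations. \textit{Quantum Topol.} 9 (2018), 39--117.
\bibitem[MSS15]{mss} S.~Morita, T.~Sakasai and M.~Suzuki. Structure of symplectic invariant Lie subalgebras of symplectic derivation Lie algebras. \textit{Adv. Math.} 282 (2015), 291--334.
\bibitem[MSS26]{mss2} S.~Morita, T.~Sakasai and M.~Suzuki. The first Galois obstruction in the Johnson cokernel. arXiv:2608.17673.
\bibitem[NW26]{nw} F.~Naef and T.~Willwacher. The Johnson homomorphism, embedding calculus and graph complexes. arXiv:2602.09915.
\bibitem[NTU95]{ntu} H.~Nakamura, N.~Takao and R.~Ueno. Some stability properties of Teichm\"uller modular function fields with pro-$l$ weight structures. \textit{Math. Ann.} 302 (1995), 197--213.
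\bibitem[Ope26]{openai} OpenAI. The Deligne--Drinfeld conjecture. Preprint, September 2026, \texttt{github.com/openai/math}.
\bibitem[Tan25]{tan} T.~Taniguchi. Drinfeld associators and Kashiwara--Vergne associators in higher genera. arXiv:2511.00473.
\bibitem[Tan26]{tan2} T.~Taniguchi. The framed version of the universal KZB connection in higher genera (with an appendix by B.~Enriquez and T.~Taniguchi). arXiv:2607.04342.
\bibitem[Wil15]{willwacher} T.~Willwacher. M.~Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra. \textit{Invent. Math.} 200 (2015), 671--760.
\end{thebibliography}

\end{document}
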